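# Link Floer homology is the logarithmic Hochschild homology of Soergel bimodules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the full link Floer complex of a braid closure, with integer coefficients, is computed by Soergel bimodules. One takes the Rouquier complex of the braid, adjoins the ratios $x_i'/x_i$, and closes the braid with a multiplicative Koszul complex in place of the additive one that computes Hochschild homology. On a single Soergel bimodule the two closures have naturally isomorphic homology. This gives one spectral sequence from HOMFLY-PT homology to knot Floer homology, for all links and all coefficients, whose first differential has the degree predicted by Dunfield, Gukov and Rasmussen. It also gives a spectral sequence from $y$-ified homology to full link Floer homology, and proves Dowlin's conjecture on $\mathfrak{sl}_N$ homology for every $N$.

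## 1. Introduction

### 1.1. The problem and previous results

Sartori [Sa] computed certain Soergel modules in order to make explicit a categorification of the $\mathfrak{gl}(1|1)$-representations underlying the Alexander polynomial. The question behind this programme is whether Soergel's theory produces knot Floer homology. Lauda and Manion [LM] related Sartori's algebras to the bordered algebras of Ozsváth and Szabó. For links, the best results I know of are the following.

* Ozsváth and Szabó [OS] computed $HFK^-$ from a cube of resolutions with twisted coefficients. Whether such a cube can recover the full knot Floer complex was left open; see [M2].
* Dunfield, Gukov and Rasmussen [DGR] conjectured that reduced HOMFLY-PT homology has a differential $d_0$ of degree $(-2,0,-3)$ leading to $\widehat{HFK}$. Manolescu [M1] conjectured that HOMFLY-PT homology is the $E_2$ page of the untwisted cube. Dowlin [D1] matched the vertices of the two cubes as graded vector spaces, but not the edge maps.
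* Beliakova, Putyra, Robert and Wagner [BPRW] proved the resulting rank inequality for knots in characteristic zero. They use two successive spectral sequences, passing through $\mathfrak{gl}_0$ homology.
* Dowlin [D3] constructed a spectral sequence from Khovanov homology to knot Floer homology. His conjecture for $\mathfrak{sl}_N$ homology [D2, Conjecture 1.6] remained open for $N\ge3$; see [We].
* Popović [Po] built a complex over $\mathbb F[U,V]$ from HOMFLY-PT homology. It resembles the full knot Floer complex but differs from it in general.

### 1.2. The construction

Let $R=\mathbb Z[x_1,\dots,x_n]$ and $B_i=R\otimes_{R^{s_i}}R$. A *Soergel bimodule* is a graded direct summand of a finite sum of shifted tensor products of the $B_i$. Write $x_k$ and $x_k'$ for the two actions. The product $\Pi=x_1\cdots x_n$ acts in the same way on both sides. Put
$$\delta_i=\sum_{k\le i}(x_k'-x_k),\qquad \lambda_i=\prod_{k\le i}\frac{x_k'}{x_k},$$
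so that $\delta_0=\delta_n=0$ and $\lambda_0=\lambda_n=1$. Define
$$B^{\log}=\mathbb Z[\lambda_1^{\pm1},\dots,\lambda_{n-1}^{\pm1}]\cdot B\ \subset\ B[\Pi^{-1}].$$
This is an additive functor of $B$. The name is borrowed from logarithmic Hochschild homology [Ro].

Let $\beta$ be a braid word on $n$ upward strands, with writhe $w$, whose closure $L$ has $\ell$ components. At a crossing $p$, let $a,b$ be the variables of the outgoing left and right edges, and $c,d$ those of the incoming left and right edges. Put
$$\rho_p=a+b-c-d,\qquad \tau_p=a-d.$$
The *unzip* map $B_i\to R$ sends $1$ to $1$, and the *zip* map $R\to B_i$ sends $1$ to $\tau_p$. The Rouquier complex $F(\beta)$ is the tensor product of $[B_i\to R]$ for positive crossings and $[R\to B_i]$ for negative crossings, with $R$ in cohomological degree $t=0$. It has a polynomial grading $\deg$, in which $x_i$ has degree $1$, while $1\in R$ and the differential have degree $0$.

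We use the $y$-ification $F^y(\beta)$ of Gorsky and Hogancamp [GH]. Adjoin a variable $V_k$ for each component of $L$. At $p$, let $u_p$ be the variable of the strand from $d$ to $a$ minus the variable of the strand from $c$ to $b$. Add to the factor at $p$ the opposite map (zip or unzip) multiplied by $u_p$. If $y_i$ is the variable of the component through the $i$-th endpoint of $\beta$, the new differential squares to
$$\sum_pu_p\tau_p=\sum_iy_i(x_i'-x_i).$$

For sequences $(f_i)$ and $(g_i)$, let $\operatorname{Kos}(f_i;g_i)$ be the exterior algebra on generators $\theta_i$ with the operator $\sum_i(f_i\iota_i+g_i\theta_i)$, where $\iota_i$ is contraction. Its square is $\sum f_ig_i$. We write $j$ for exterior degree, and give $\theta_i$, $\lambda_i$ and $V_k$ polynomial degree $0$. Since $\lambda_ix_i=\lambda_{i-1}x_i'$, the following is a chain complex:
$$\mathcal C(\beta)=F^y(\beta)^{\log}\otimes\operatorname{Kos}\big(\lambda_i-1;\ x_{i+1}'y_{i+1}-x_iy_i\big)_{1\le i<n}.$$

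### 1.3. Results

Let $CFL(L)$ be the full link Floer complex over $\mathbb Z[U_1,\dots,U_\ell,V_1,\dots,V_\ell]$, with the signs of grid homology. For a knot it carries the same information as $CFK^\infty$. Setting all $V_k=0$ gives the complex computing $HFL^-$. Let $M$ be the Maslov grading, and let $A$ be the symmetric total Alexander grading minus $(\ell-1)/2$.

Let $U_k$ act on $\mathcal C(\beta)$ as one of the $x_i$ on the $k$-th component, with $U_1=x_n$. Write $\deg_V$ for the degree in the $V_k$.

**Theorem A.** *$CFL(L)$ and $\mathcal C(\beta)$ are quasi-isomorphic as bigraded complexes over $\mathbb Z[U_k,V_k]$, where*
$$M=j-t-2\deg-(n-1),\qquad A=\deg_V-\deg+\tfrac12(w-n+1).\tag{1}$$

*Example.* For $n=2$ we have $B_1^{\log}=R[\lambda^{\pm1}]/\big((\lambda-1)(\lambda x_1-x_2)\big)$. For the positive trefoil, $F(\beta)^{\log}$ is homotopy equivalent to
$$B_1^{\log}\xrightarrow{\lambda x_1-x_2}B_1^{\log}\xrightarrow{x_1(\lambda-1)}B_1^{\log}\longrightarrow R.$$
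Its homology is $\mathbb Z[x_1,\lambda^{\pm1}]\oplus\mathbb Z[\lambda^{\pm1}]$. Setting $\lambda=1$ gives $HFK^-=\mathbb Z[U]\oplus\mathbb Z$, generated in bidegrees $(M,A)=(-2,-1)$ and $(0,1)$.

To compare with Khovanov–Rozansky homology, put
$$H^{\rm add}(B)=H\big(B\otimes\operatorname{Kos}(\delta_i;0)_{i<n}\big),\qquad H^{\log}(B)=H\big(B^{\log}\otimes\operatorname{Kos}(\lambda_i-1;0)_{i<n}\big).$$
Since $\delta_n=0$, the Hochschild homology of $B$ consists of two copies of $H^{\rm add}(B)$.

**Theorem B.** *For every Soergel bimodule $B$, the modules $H^{\rm add}(B)$ and $H^{\log}(B)$ are free over $R$. They are isomorphic, naturally in $B$ and compatibly with $j$ and $\deg$.*

The homology of $H^{\rm add}(F(\beta))$ is the middle HOMFLY-PT homology $H(L)$. Dividing first by $x_n$ gives the reduced homology $\overline H(L)$ [KR2, Kh, Ra, Kr]. The gradings of [DGR] are
$$\mathsf a=w+n-1-2j,\qquad \mathsf q=2\deg-w+n-1,\qquad \mathsf t=n-1-j-t.$$
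The homology of $H^{\rm add}(F^y(\beta))$ is the middle version $HY(L)$ of $y$-ified homology.

**Theorem C.** *For every link $L$ and every commutative coefficient ring there are spectral sequences, beginning at $E_2$,*
$$HY(L)\Rightarrow H(CFL(L)),\qquad H(L)\Rightarrow HFL^-(L),\qquad \overline H(L)\Rightarrow H\big(CFL(L)/(U_1,V_1,\dots,V_\ell)\big).$$
*For a knot the last group is $\widehat{HFK}$. In the last two sequences the differential $d^r$ has $(\mathsf a,\mathsf q,\mathsf t)$-degree $(2-2r,\,0,\,1-2r)$, and $A=-\mathsf q/2$, $M=\mathsf t-\mathsf a-\mathsf q$.*

In particular $d^2$ has degree $(-2,0,-3)$, the degree predicted for $d_0$.

Dowlin [D2] defines $\widehat{HFK}_N(L)$ over $\mathbb Q$ as follows. Take any multi-pointed Heegaard diagram, give an $X$-basepoint lying between $O$-basepoints with variables $U,U'$ the weight $(U^N-U'^N)/(U-U')$, and set $U_1=0$. The unreduced group $HFK_N(L)$ is the reduced group of $L\sqcup\text{unknot}$, reduced at the unknot. Both are graded by $\mathrm{gr}_N=-NM+2(N-1)A$.

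**Theorem D (Dowlin's conjecture).** *For every link $L$ and every $N\ge1$ there are spectral sequences from reduced and unreduced rational $\mathfrak{sl}_N$ homology,*
$$\overline H_N(L)\Rightarrow\widehat{HFK}_N(L),\qquad H_N(L)\Rightarrow HFK_N(L).$$
*The grading $\mathrm{gr}_N$ corresponds to the quantum grading plus $N$ times the homological grading.*

I do not claim that any of these sequences degenerates, or that the higher pages are link invariants.

The proof of Theorem A builds on [OS] and [M1], from which I take the toric ("non-local") relations, the planar Heegaard diagrams and the local configuration at a crossing. The main new step is to join the strands of the braid by extra edges with weights $\lambda_i$. Each vertex of the cube then has homology $B^{\log}$, concentrated in one degree. This forces all the maps in the cube, including those that cross $X$-basepoints.

## 2. Algebraic preliminaries

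**Lemma 2.1.** *Let $(P,D)$ be a differential module with a finite auxiliary grading, and let $D=D_{-1}+D_0+D_1+\cdots$, where $D_k$ has degree $k$. If $H(P,D_{-1})$ lies in one degree, then $(P,D)$ is quasi-isomorphic to $(H(P,D_{-1}),D_0)$.*

*Proof.* Say the degree is $0$. The submodule $P'=P_{>0}\oplus\ker(D_{-1}|_{P_0})$ is stable under $D$. The maps $P\leftarrow P'\to H(P,D_{-1})$ are chain maps. They induce isomorphisms on $D_{-1}$-homology, and the filtration is finite. ∎

These maps respect any further gradings and module structures.

We also use the acyclicity lemma of Peskine and Szpiro [BH, §1.4], in the following form.

**Lemma 2.2.** *Let $P$ be a bounded complex of finitely generated free modules over a Cohen–Macaulay ring, with $P_i=0$ for $i>k$. If $H(P)$ is killed by an ideal of height at least $k$, then $H_i(P)=0$ for $i>0$.*

### Toric rings of graphs

Let $G$ be a finite directed graph with a variable $U_e$ for each edge. For a vertex $X$ put
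$$Q_X=\prod_{e\text{ leaves }X}U_e-\prod_{e\text{ enters }X}U_e.$$
Then $\mathbb Z[U_e^{\pm1}]/(Q_X)$ is the group ring of $H^1(G;\mathbb Z)$. Let $\mathcal A_G$ be the subring generated by the $U_e$. It is a domain of dimension $1+b_1(G)$, and subdividing an edge does not change it.

Any linearly independent set of edges in $H^1(G;\mathbb Z)$ extends to a basis, namely the complement of a spanning forest. So the monoid generated by the edges is normal, and $\mathcal A_G$ is Cohen–Macaulay by Hochster's theorem [Ho].

We have $H^1(G-e)=H^1(G)/\mathbb Ze$. Two monomials whose exponents differ by a multiple of $e$ agree modulo $U_e-1$. Hence
$$\mathcal A_G/(U_e-1)=\mathcal A_{G-e}.\tag{2}$$
The element $U_e-1$ is zero if $e$ is a bridge, and is a nonzerodivisor otherwise.

Let $B=B_{i_1}\otimes_R\cdots\otimes_RB_{i_m}$, and draw the corresponding braid with $m$ four-valent vertices. As a ring, $B$ is the polynomial ring on the edges modulo the regular sequence formed by $\rho_p$ and $ab-cd$ at all vertices $p$.

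Close the braid around the axis, inserting a vertex $z_i$ on the $i$-th closing arc. The edge $x_i'$ enters $z_i$ and the edge $x_i$ leaves it. Add an edge from $z_i$ to $z_{i+1}$, called a *rung*, with variable $\lambda_i$. Call the resulting connected planar graph $G$. Then
$$Q_{z_i}=\lambda_ix_i-\lambda_{i-1}x_i'.$$

**Proposition 2.3.** *The Koszul complex of the $m$ elements $\rho_p$ over $\mathcal A_G[\lambda^{-1}]$ is a resolution of $B^{\log}$.*

*Proof.* The domain $\mathcal A_G[\lambda^{-1}]$ is Cohen–Macaulay of dimension $n+m+1$. Let $S$ be its quotient by the $\rho_p$. It is a quotient of $B[\lambda^{\pm1}]/(Q_{z_i})$. The product of the $n$ edge variables at any height of the braid is $\Pi$. So inverting $\Pi$ inverts every edge variable, and $S[\Pi^{-1}]=B[\Pi^{-1}]$. This ring has dimension $n+1$.

Consider the locus in $\operatorname{Spec}S$ where exactly $k\ge1$ of the $x_i$ vanish. Since $B$ is finite over $R$, its image in $\operatorname{Spec}B$ has dimension at most $n+1-k$. The ratio $\lambda_i/\lambda_{i-1}$ is determined whenever $x_i\ne0$, and the product of the $n$ ratios is $1$. So the fibres have dimension at most $k-1$. Thus $\dim S/(\Pi)\le n$.

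It follows that the $\rho_p$ generate an ideal of height $m$. Their Koszul complex is therefore a resolution, and every associated prime of $S$ has dimension $n+1$. No such prime contains $\Pi$. So $S$ embeds in $B[\Pi^{-1}]$, and its image is $B^{\log}$. ∎

## 3. Proof of Theorem B

**Freeness.** We use an induction like that of Rasmussen [Ra] for Hochschild homology. Both functors are additive and take values in finitely generated graded $R$-modules. So it suffices to treat $B=B_{i_1}\cdots B_{i_m}$. We induct on $n$, and then on $m$.

Up to grading shifts, the following isomorphisms hold over $\mathbb Z$ [EK, Kr]:
$$B_iB_i\cong B_i\oplus B_i,\qquad B_iB_k\cong B_kB_i\ \ (|i-k|>1),$$
$$B_iB_{i+1}B_i\oplus B_{i+1}\cong B_{i+1}B_iB_{i+1}\oplus B_i.$$
Given the result for shorter words, freeness is therefore invariant under braid moves. A non-reduced word can be changed by braid moves into one with two equal adjacent letters, and is then handled by the first isomorphism. A reduced word can be changed into one containing the letter $n-1$ at most once. In this case let $B'$ be the bimodule on $n-1$ strands obtained by omitting that letter. We claim that each functor sends $B$ to two shifted copies of its value on $B'$, with $x_n$ adjoined.

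If the letter does not occur, this holds because $B=B'[x_n]$ and $\delta_{n-1}=\lambda_{n-1}-1=0$. Suppose it occurs once, at the vertex $p$.

For $H^{\rm add}$, resolve $B$ by the Koszul complex of its defining relations. On $B$ we have $\delta_{n-1}=d-b$. After dividing by $d-b$, the relations at $p$ become $a-c$ and $(a-c)x_n$. Dividing by the first turns the second into zero. This proves the claim.

For $H^{\log}$, Proposition 2.3 shows that we are computing the Koszul homology of $\mathcal A_G$ with respect to all the $\rho_q$ and all the $\lambda_i-1$. The last rung is not a bridge, so by (2) we may delete it together with the element $\lambda_{n-1}-1$. The last strand is then a loop at $p$. The toric ring of the resulting graph is $\mathcal A_{G'}[x_n]$, where $G'$ is the graph of $B'$. In this ring $a=c$ and $b=d=x_n$, so $\rho_p=0$. This proves the claim again.

**Comparison.** Let $\mathfrak p\subset R$ be a prime of height at most one. The bimodule $B$ is free over $R$. Over $\mathbb Q(x)$ it is a sum of bimodules on which $x'=\sigma(x)$, for permutations $\sigma$. So $B_{\mathfrak p}$ is a module over the coordinate ring of the reduced union of the graphs of all permutations, taken over $R_{\mathfrak p}$.

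Two distinct graphs meet over $R_{\mathfrak p}$ only if $\mathfrak p=(x_i-x_k)$ and the permutations differ by the transposition $(i\,k)$. Decompose $B_{\mathfrak p}$ and $B^{\log}_{\mathfrak p}$ according to the connected components of the union.

On a component that misses the diagonal, the elements $x_i'-x_i$ generate the unit ideal. They lie in both the ideal $(\delta_i)$ and the ideal $(\lambda_i-1)$, so both Koszul complexes are acyclic there. For the component containing the diagonal there are two cases.

1. The component is the diagonal alone. Then $B^{\log}=B$ on it, and both differentials vanish.
2. We have $\mathfrak p=(x_i-x_k)$ with $i<k$, and the component consists of the graphs of $1$ and $(i\,k)$. Then $\Pi$ is a unit, so again $B^{\log}=B$. On each of the two graphs, $\lambda_r-1=\delta_r/x_i$ for every $r$. So the two differentials differ by the unit $x_i$.

In both cases the two complexes have the same cycles and the same boundaries.

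In degree $j=0$ there is a natural surjection $B/(\delta_i)\to B^{\log}/(\lambda_i-1)$. It is an isomorphism at $\mathfrak p=0$ and its source is free, so it is an isomorphism. Call this module $H_0$. Reducing cycles modulo the respective ideals gives natural maps
$$H^{\rm add}(B)\longrightarrow H_0\otimes\textstyle\bigwedge(\theta_1,\dots,\theta_{n-1})\longleftarrow H^{\log}(B).\tag{3}$$
They are isomorphisms at $\mathfrak p=0$, hence injective. Their images agree at every prime of height one. A free $R$-module is the intersection of its localizations at these primes, so the images are equal. This proves Theorem B. ∎

We write $\mathcal T(B)$ for the common image in (3).

*Remark.* Delete all rungs using (2). Proposition 2.3 then identifies $H^{\log}(B)$ with the Koszul homology of the $\rho_p$ on the toric ring of the closed singular braid, tensored with an exterior algebra having one generator for each additional connected component. This is the module that Manolescu assigns to a resolution. So Theorem B proves [M1, Conjecture 1.3(a)] over $\mathbb Z$, by an isomorphism that is natural for all bimodule maps.

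## 4. Floer complexes of planar graphs

### 4.1. The facts we use

Consider a toroidal $g\times g$ grid with exactly one $X$ and at least one $O$ in each row and column. It describes a directed spatial graph $G$ whose vertices are the $X$'s. Each $O$ gives an edge, running vertically from the $X$ in its column and then horizontally to the $X$ in its row. Vertical segments pass over horizontal ones.

The module $GC$ is freely generated over $\mathbb Z[U_e,V_X]$ by grid states, and
$$\partial\mathbf x=\sum_{\mathbf y}\ \sum_{r}\ \operatorname{sign}(r)\prod_eU_e^{O_e(r)}\prod_XV_X^{X(r)}\ \mathbf y.$$
Here $r$ runs over empty rectangles from $\mathbf x$ to $\mathbf y$; their lower left and upper right corners lie in $\mathbf x$. The Maslov grading $h$ defined by the $X$'s satisfies $h(U_e)=0$ and $h(V_X)=-2$, and $\partial$ lowers it by one. Write $C(G)=GC/(V_X)$.

We use three standard facts.

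**(G1)** Sign assignments exist, do not depend on the markings, and are unique up to changing signs of generators [MOST; OSS, Ch. 15]. We normalize them so that thin vertical annuli count $+1$ and thin horizontal annuli count $-1$. Then
$$\partial^2=\omega:=\sum_XV_XQ_X.$$

Let $\xi$ be a lattice point, and delete the two circles through it. States containing $\xi$ become the states of the smaller grid. Empty rectangles between them become the empty rectangles avoiding the square that contains $\xi$. Their signs extend to a sign assignment on the smaller grid. To see this, use the construction of signs from the spin extension of $S_g$ [Ga; OSS, §15.2], number the circles so that those through $\xi$ come last, and restrict to $S_{g-1}$.

**(G2)** If the grid describes a link, then setting $V_X=V_k$ for all $X$ on the $k$-th component gives $CFL(L)$, up to homotopy equivalence over $\mathbb Z[U_k,V_k]$ [MOS, MOST].

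**(G3)** A grid is a Heegaard diagram for the complement of $G$, with one suture for each marking. Alishahi and Eftekhary [AE, Theorem 1.1] associate to an admissible diagram of a balanced sutured manifold an integral complex with one variable for each suture, and prove that its homotopy type is an invariant. Their orientations count the two kinds of boundary degeneration with opposite signs, so on a grid they give a sign assignment (compare [Sk]).

Setting the $X$-variables to zero, we conclude that $C(G)$ can be computed, as a relatively $h$-graded complex over $\mathbb Z[U_e]$, from any admissible Heegaard diagram of $G$. Here admissibility means that every nonzero periodic domain avoiding the $X$'s has coefficients of both signs.

### 4.2. The planar computation

**Proposition 4.1.** *Let $G$ be a subdivision of a closed singular braid with rungs, as in Section 2. Then $H(C(G))$ lies in a single $h$-degree and is isomorphic to $\mathcal A_G$.*

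*Proof.* Let $g$ be the number of vertices. Setting all $U_e=1$ gives the hat complex of $S^3$ with $g$ basepoints, whose mod $2$ homology is that of the torus $T^{g-1}$. Normalize $h$ so that this homology lies in degrees $0,\dots,g-1$.

*Step 1: a planar diagram.* Draw $G$ on $S^2$, with an $X$ at each vertex and an $O$ at the midpoint of each edge. Choose a root vertex $X_0$. For every other vertex, draw an $\alpha$-curve around its incoming half-edges and a $\beta$-curve around its outgoing half-edges, enclosing the markings at their ends. This is the planar diagram of [OS, M1].

Periodic domains avoiding the $X$'s are linear combinations of the differences between the $\alpha$-disc and the $\beta$-disc of a vertex. Each disc contains a point lying in no other disc, so the diagram is admissible.

The incoming edges at each vertex are consecutive. Hence the curves meet in two points near each non-root vertex, and in two points on each edge between non-root vertices. In each pair, one point is on the left and one on the right of the direction of travel. A generator consists of a union of disjoint directed cycles avoiding $X_0$, together with a choice of left or right at each edge of these cycles and at each remaining non-root vertex.

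Call a cycle *left* or *right* according to which of its sides does not contain $X_0$. We claim that, after possibly exchanging the words left and right,
$$h=\#\{\text{left points}\}+\#\{\text{left cycles}\}-\#\{\text{right cycles}\}.\tag{4}$$

A domain $\phi$ from $\mathbf x$ to $\mathbf y$ gives $h(\mathbf x)-h(\mathbf y)=\mu(\phi)-2n_X(\phi)$. Name the sides so that the bigon around an $O$ goes from the left point to the right point. The bigon around an $X$ then goes from right to left, and has $\mu-2n_X=-1$. In both cases the left point has degree one more than the right point.

To compare a generator with the one obtained by omitting a cycle, retract the parts of the curves that run along unused edges. This isotopy crosses no $X$ and is supported away from the two generators, so it preserves their degrees.

Let the cycle have $r$ edges. Its side away from $X_0$ now contains an embedded $2r$-gon with convex corners, which alternate between the edge points and the vertex points on that side. If the polygon contains $k$ of the $X$'s, it also contains $k$ points common to both generators. Lipshitz's formula [Li] gives
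$$\mu=(1-r/2)+(r/2+2k),$$
so $\mu-2n_X=1$. At an edge point the polygon occupies the quadrant opposite the $O$-bigon. So it starts at the edge points for a left cycle, and ends at them for a right cycle.

This proves (4) up to a constant. Retracting along all edges leaves only the $2^{g-1}$ generators without cycles, so the constant is zero.

*Step 2: two choices of root.* Every embedded directed cycle of $G$ winds once around the braid axis, in the direction of the braid. One of the vertices $z_1,z_n$ lies on the innermost face and the other on the outermost face. So with one of them as root all cycles are left, and with the other all cycles are right. By (4) and (G3), $C(G)$ is homotopy equivalent to each of the following:

* a finite free complex in degrees $\ge0$, of rank one in degree $0$;
* a finite free complex in degrees $\le g-1$.

*Step 3: the support.* The terms of $\partial^2=\omega$ linear in $V_X$ show that $Q_X$ kills $H(C(G))$. Let $\mathfrak n$ be the kernel of $\mathbb Z[U_e]\to\mathcal A_G$, a prime of height $g-1$. We claim that any other prime $\mathfrak p$ containing all the $Q_X$ has height at least $g$.

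If $\mathfrak p$ contains no $U_e$, then it contains $\mathfrak n$ and the claim is clear. Otherwise let $Z=\{e:U_e\in\mathfrak p\}$, and let $W$ be the set of endpoints of edges in $Z$. Since $Q_X\in\mathfrak p$, every $X\in W$ has an outgoing edge in $Z$. So $|Z|\ge|W|$.

The relations $Q_X$ for $X\notin W$ involve only variables outside $Z$. The coboundaries of these vertices are linearly independent, because $G$ is connected and $W\neq\emptyset$. So these relations cut out a subscheme of codimension $g-|W|$ in the torus with coordinates $U_e$, $e\notin Z$. Hence $\operatorname{ht}\mathfrak p\ge|Z|+g-|W|\ge g$.

*Step 4: conclusion.* By Steps 2 and 3 and Lemma 2.2, the homology lies in degree $0$. It is a cyclic module $\mathbb Z[U_e]/\mathfrak a$ of projective dimension at most $g-1$. It is nonzero, because the specialization $U_e=1$ is not acyclic.

Its associated primes therefore have height at most $g-1$, so by Step 3 the only one is $\mathfrak n$. Thus $\mathfrak a\subset\mathfrak n$, and each $U_e$ is a nonzerodivisor modulo $\mathfrak a$. Since $\mathfrak a$ contains the $Q_X$, it contains their saturation $\mathfrak n$. ∎

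## 5. Proof of Theorem A

### 5.1. The grid

Add the vertices $z_i$ and the rungs to the closed braid diagram of $\beta$. By a planar isotopy, make the diagram rectilinear with the following local forms.

* At a negative crossing, the two strands arrive from the left in adjacent rows and turn upward in adjacent columns. They turn in the NE and SW squares of a $2\times2$ block.
* At a positive crossing we use the mirror image. The strands arrive from the right and turn in the NW and SE squares.
* The vertex $z_i$ is at $(-i,i)$. Its rung goes up to $(-i,i+1)$ and then left to $z_{i+1}$. The $i$-th strand comes down to $(-i+\frac12,i)$, goes left to $z_i$, goes up to $(-i,i+\frac12)$, and leaves to the left.

Put all other segments on distinct lines. Mark turns from horizontal to vertical by $X$, and turns from vertical to horizontal by $O$. This gives a grid as in Section 4.1. Each rung is a single $O$, and erasing these $O$'s, that is, setting $\lambda_i=1$, gives a grid diagram of $L$.

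Besides $h$, the module $GC$ has the Alexander grading of this link diagram, in which $\lambda_i$ has degree zero. All constructions below are homogeneous for both gradings.

Let $\xi_p$ be the centre of the block at the crossing $p$. Moving the two $X$'s to the other diagonal of the block gives the oriented smoothing at $p$. Deleting the two circles through $\xi_p$ and merging the two $X$'s gives a four-valent vertex at $p$.

Let $\mathbb L$ be the localization of $\mathbb Z[\lambda_1,\dots,\lambda_{n-1}]$ at the polynomials with value $1$ at $(1,\dots,1)$. We extend scalars to $\mathbb L$ from now on.

### 5.2. A cube with all basepoints allowed

At $p$, let $V'$ be the variable of the $X$ on the strand from $d$ to $a$, and let $V''$ be the variable of the other $X$. Use the coordinates $v_p=V''$ and $u_p=V'-V''$. The contribution of $p$ to $\omega$ is
$$v_p\rho_p+u_p\tau_p.$$

Let $f_p$ multiply the states containing $\xi_p$ by $v_p$ and fix all other states. For a rectangle from $\mathbf x$ to $\mathbf y$, the multiplicities in the four squares of the block satisfy
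$$n_{NE}+n_{SW}-n_{NW}-n_{SE}=[\xi_p\in\mathbf x]-[\xi_p\in\mathbf y].$$
So when $u_p=0$, the map $f_p$ intertwines the differentials. It goes from the crossing to the smoothing if $p$ is negative, and from the smoothing to the crossing if $p$ is positive.

We modify $(GC,\partial)$ one crossing at a time. At each stage we have a free module $P$, with a basis of copies of grid states, and an operator $D$ with $D^2=\omega$. For an untreated crossing $p$, write $D=D^0+u_pE$ with $D^0=D|_{u_p=0}$, and put
$$D'=f_pD^0f_p^{-1}\ \ (p\text{ negative}),\qquad D'=f_p^{-1}D^0f_p\ \ (p\text{ positive}).$$
We maintain the condition that $D'$ involves no negative power of $v_p$. It holds initially by the previous paragraph.

To treat $p$, replace $P$ by $P\oplus P\oplus P$, and replace $D$ by
$$\begin{pmatrix}D&0&0\\-u_pf_pE&D'&u_p\tau_p\\ f_p&1&-D'\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}D&-u_pEf_p&f_p\\0&D'&1\\0&u_p\tau_p&-D'\end{pmatrix}$$
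for $p$ negative or positive respectively. Grade the new copies so that the matrix is homogeneous.

Write elements as $(m_1,m_2,m_3)$. In the first case replace the coordinate $m_2$ by $m_2+f_pm_1$. In the second case replace $m_1$ by $m_1-f_pm_2$. The matrix becomes the direct sum of $D$ and its lower right $2\times2$ block. That block squares to $D'^2+u_p\tau_p=\omega$, and it is contractible because of the entry $1$.

Each block of the new matrix is diagonal, or is obtained from $D$ by operations on its entries that involve only $u_p$ and $v_p$. So our condition persists at the untreated crossings.

Call the middle copy *smooth* at $p$ and give it $t_p=0$. Call the other two copies *singular*, and give them $t_p=1$ if $p$ is negative and $t_p=-1$ if $p$ is positive. Every entry that lowers $t_p$ is divisible by $u_p$, and later steps preserve this.

After all crossings are treated, we have $P=\bigoplus_IP_I$, indexed by the complete resolutions $I$ of $\beta$, with the following properties.

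* **(P1)** $(P,D)$ is isomorphic to the direct sum of $(GC,\partial)$ and a contractible summand.
* **(P2)** An entry of $D$ that lowers $t_p$ for all $p$ in some set is divisible by the product of the corresponding $u_p$.
* **(P3)** When all $u_p=0$, the diagonal block $P_I$ is the total complex of the commuting cube of maps $f_p$, for $p$ singular in $I$. In all grid complexes of this cube the other crossings are smoothed.

### 5.3. The vertices

Let $B_I$ and $G_I$ be the bimodule and the graph with rungs associated with $I$.

**Lemma 5.1.** *When all $V_X=0$, the homology $H_I$ of the diagonal block $P_I$ lies in one $h$-degree. Up to a grading shift it is isomorphic to $B_I^{\log}\otimes_{\mathbb Z[\lambda]}\mathbb L$.*

*Proof.* Keep the variables $v_p$ for $p$ singular in $I$, and set the remaining $V$-coordinates, including all $u_p$, to zero. The differential of $P_I$ then squares to $\sum v_p\rho_p$. So $P_I\otimes\operatorname{Kos}(v_p;-\rho_p)$ is a complex. We apply Lemma 2.1 to it in two ways.

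Using exterior degree, we find that it is quasi-isomorphic to $P_I/(v_p)$, whose homology is $H_I$.

Next use the position in the cube of (P3), so that $D_{-1}=\sum\pm f_p$. On the copies of a given state, this is a Koszul complex on elements that are each $v_p$ or $1$. Its homology lies in the last position. It is killed by the $v_p$, and has a basis over $\mathbb L[U_e]$ consisting of the states that contain $\xi_p$ for every singular $p$. By (G1), the induced complex is
$$C(G_I)\otimes\operatorname{Kos}(0;-\rho_p),$$
with the edges of $G_I$ subdivided. Now apply Propositions 4.1 and 2.3. The isomorphism is homogeneous, because a generator of a graded module that is free of rank one over a graded domain is homogeneous. ∎

### 5.4. The edges

Put $t=\sum t_p$. Give each basis element of $P$ the auxiliary degree $h+t$, and give the coefficient ring auxiliary degree zero.

A term of $D$ of degree $k$ in the $V_X$ changes the $h$-degree of basis elements by $2k-1$. By (P2) it lowers at most $k$ of the $t_p$. So its auxiliary degree is at least $k-1$. Hence $D=D_{-1}+D_0+\cdots$, where $D_{-1}$ is the sum of the diagonal blocks at $V=0$, and
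$$D_0=\sum_p(\mu_p+u_p\eta_p).$$
Here $\mu_p$ raises $t_p$ and $\eta_p$ lowers it. Neither changes another coordinate or involves the $V_X$.

On $H(P,D_{-1})=\bigoplus_IH_I[V_X]$ we have $D_0^2=\omega$. On this module $\omega=\sum u_p\tau_p$, since the $\rho_p$ and the remaining $Q_X$ act as zero. Comparing coefficients, we find that maps belonging to different crossings anticommute, and that
$$\mu_p\eta_p+\eta_p\mu_p=\tau_p.\tag{5}$$

Consider an edge of the cube at a crossing $p$ between positions $i$ and $i+1$. Of the two maps $\mu_p$ and $\eta_p$, let $\phi:H_{\rm sing}\to H_{\rm sm}$ be the one that starts at the singular resolution, and let $\psi$ be the other. Choose homogeneous generators, and write $\phi(1)=\kappa$ and $\psi(1)=\zeta$. By (5), $\kappa\zeta=\tau_p$ in $H_{\rm sm}$.

Apply the ring homomorphism to $R$ that smooths every vertex and sends each $\lambda_k$ to $1$. It sends $\tau_p$ to the irreducible element $x_i-x_{i+1}$. So $\phi\ne0$, and the two ends of the edge have the same auxiliary degree. Since the cube is connected, **$H(P,D_{-1})$ lies in a single auxiliary degree.**

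Moreover, one of $\kappa,\zeta$ maps to $\pm1$. That element has polynomial degree zero, so it comes from an element of $\mathbb L$ with value $\pm1$ at $\lambda=1$. It is therefore a unit.

Suppose $\zeta$ were a unit. Then $\psi$ would be onto, and $a-c$ would kill $H_{\rm sing}$. But there is a ring homomorphism $H_{\rm sing}\to\mathbb Q(x)$ that lets the strands cross at $p$ and smooths all other vertices. It sends $\lambda_i$ to $x_{i+1}/x_i$, the other $\lambda_k$ to $1$, and $a-c$ to $x_{i+1}-x_i\ne0$. This is a contradiction. So $\kappa$ is a unit and $\phi$ is onto.

Choose a generator at the completely singular resolution, and use its images under the maps $\phi$ as generators of the other $H_I$. Since these maps anticommute, each becomes the unzip map with the usual sign of a tensor product. Since $\phi$ is onto and $\psi\phi=\tau_p$, the map $\psi$ is the zip map with the same sign.

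Thus $(H(P,D_{-1}),D_0)$ is $F^y(\beta)^{\log}\otimes\mathbb L$, with the $u_p$ as independent variables. The identification respects both gradings up to overall shifts.

### 5.5. Closing the braid

Substitute for the $V_X$ any polynomials in the edge variables of $L$ and further parameters, such that $\omega$ vanishes at $\lambda=1$. Let $y_i$ be the value of $V_{z_i}$. Then
$$\omega=\sum_{i<n}(\lambda_i-1)(x_iy_i-x_{i+1}'y_{i+1}).$$
Put $\mathcal K=\operatorname{Kos}(\lambda_i-1;\,x_{i+1}'y_{i+1}-x_iy_i)$. We obtain quasi-isomorphisms of complexes
$$GC|_{\lambda=1}\ \simeq\ GC\otimes\mathcal K\ \simeq\ P\otimes\mathcal K\ \simeq\ F^y(\beta)^{\log}\otimes\mathcal K.\tag{6}$$

The first is Lemma 2.1 for exterior degree. The second is (P1). The third is Lemma 2.1 for the auxiliary grading of Section 5.4, with $\mathcal K$ placed in degree zero; the substitution does not change $D_{-1}$. The localization to $\mathbb L$ can be dropped, since each $\lambda_i-1$ is null-homotopic.

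For the substitution in (G2), formula (6) is Theorem A up to overall shifts of the two gradings.

To fix the shift of $M-2A$, set $V=0$ and invert the $U_k$. In our normalization, the lowest value of $M-2A$ on the resulting Floer homology is $0$. On the algebraic side, variables on the same component act equally on homology, so we may invert $\Pi$. The complex $F(\beta)[\Pi^{-1}]$ is quasi-isomorphic to the localized bimodule of the permutation of $\beta$, placed in degree $t=-w$. Its Koszul homology begins in degree $j=0$. This agrees with (1), which gives $M-2A=j-t-w$.

The shift of $M$ is fixed in Section 6.2, by an argument that uses only relative gradings. ∎

## 6. The spectral sequences

### 6.1. Proof of Theorem C

Filter $\mathcal C(\beta)$ by $t+2\deg_V$. The filtration is finite in each bidegree $(M,A)$. The operator $\sum(\lambda_i-1)\iota_i$ preserves the filtration degree, the differential of $F^y(\beta)$ raises it by one, and the remaining term raises it by two.

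So $E_1=H^{\log}(F^y(\beta))$. By Theorem B this is isomorphic to $H^{\rm add}(F^y(\beta))$ as a complex, and $E_2=HY(L)$. Setting $V=0$ gives the second sequence.

To change coefficients or to divide by $x_n$, take derived tensor products over $R$. By the freeness in Theorem B, these become ordinary tensor products on $E_1$. This gives the remaining sequences.

When $V=0$ we have a double complex. Its differential $d^r$ raises $t$ by $r$, raises $j$ by $r-1$, and preserves $\deg$. The grading statements follow from this and (1). ∎

### 6.2. Proof of Theorem D

Work over $\mathbb Q$, and choose $\beta$ so that the marked component passes through position $n$. Let $h_k$ denote the complete symmetric polynomial of degree $k$. Dowlin's substitution makes $\omega$ vanish at $\lambda=1$, and gives
$$y_i=h_{N-1}(x_i,x_i'),\qquad u_p=h_{N-1}(a,d)-h_{N-1}(b,c).$$
On the smoothing at $p$ we have $a=c$ and $b=d$, so $u_p$ acts as zero there. Both $u_p\cdot\text{zip}$ and $u_p\cdot\text{unzip}$ therefore vanish. By (6), Dowlin's complex before reduction is quasi-isomorphic to the total complex of $P_N^{\log}(F(\beta))$, where
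$$P_N^{\log}(B)=B^{\log}\otimes\operatorname{Kos}\big(\lambda_i-1;\ x_{i+1}'y_{i+1}-x_iy_i\big)_{i<n}.$$

On the Khovanov–Rozansky side [KR1], put $\pi_i=h_N(x_i,x_i')$. Eliminating the regular sequence that defines $B$ turns the factorization of a closed resolution into $B\otimes\operatorname{Kos}(x_i'-x_i;-\pi_i)_{i\le n}$, and turns the edge maps into zip and unzip [Kh, Ra]. Changing basis from the $x_i'-x_i$ to the $\delta_i$ gives $P_N(B)\otimes\operatorname{Kos}(0;-\pi_n)$, where
$$P_N(B)=B\otimes\operatorname{Kos}(\delta_i;\ \pi_{i+1}-\pi_i)_{i<n}.$$

In both $P_N^{\log}(B)$ and $P_N(B)$, first take homology with respect to the contraction part of the differential. By (3), both give $\mathcal T(B)\subset H_0\otimes\bigwedge(\theta)$. Since $x_i'=x_i$ on $H_0$, the remaining parts of the differentials induce multiplication by $N\gamma$ and $(N+1)\gamma$ respectively, where
$$\gamma=\sum_{i<n}(x_{i+1}^N-x_i^N)\theta_i.$$

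The contractions $\iota_i$ preserve $\mathcal T(B)$. They give null-homotopies of the $n-1$ elements $x_{i+1}^N-x_i^N$, which form a regular sequence both before and after setting $x_n=0$. Since $\mathcal T(B)$ is free, Lemma 2.2 shows that in both cases the homology of $\gamma$ lies in exterior degree $n-1$. Hence, naturally in $B$,
$$H\big(P_N^{\log}(B)/x_n\big)\ \cong\ \mathcal T_{n-1}(B)\big/\big(\gamma\,\mathcal T_{n-2}(B)+x_n\mathcal T_{n-1}(B)\big)\ \cong\ H\big(P_N(B)/x_n\big).\tag{7}$$

It also follows that $x_n$ is a nonzerodivisor on $H(P_N(B))$. So the unreduced Khovanov–Rozansky space of the resolution is $H(P_N(B))/x_n^N$. Its quotient by $x_n$, which is the reduced space, is (7).

Now filter $P_N^{\log}(F(\beta))/x_n$ by $t$. By (7), the $E_1$ page is the reduced $\mathfrak{sl}_N$ complex. So $E_2=\overline H_N(L)$, and the sequence converges to $\widehat{HFK}_N(L)$.

For $N=1$ all $V_X$ equal $1$, and the limit is $\widehat{HF}(S^3)$, which lies in Maslov degree $0$. The $\mathfrak{sl}_1$ space of a resolution with a four-valent vertex is zero. So the only class on $E_1$ is $\theta_1\cdots\theta_{n-1}$ at the completely smoothed resolution. It has $j=n-1$ and $t=\deg=0$. This fixes the constant in the formula for $M$ and completes the proof of (1).

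For general $N$ we have $j=n-1$ on $E_1$, and (1) gives
$$\mathrm{gr}_N=Nt+\big(2\deg+(N-1)(w-n+1)\big).$$
The expression in brackets is the quantum grading of reduced $\mathfrak{sl}_N$ homology.

Finally, apply the reduced statement to $L\sqcup\text{unknot}$, marked on the unknot. This gives $H_N(L)\Rightarrow HFK_N(L)$. ∎
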